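\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\arcosh}{\operatorname{arcosh}}
\newcommand{\sgn}{\operatorname{sgn}}

\title[Nonorientable free boundary minimal surfaces]{Nonorientable free boundary minimal surfaces in the $3$-ball by cyclically bridging copies of the equatorial disc}
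\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct compact nonorientable free boundary minimal surfaces immersed in the Euclidean unit three-ball. To our knowledge none was known before. Every sufficiently large nonorientable genus occurs, with any prescribed number of boundary components. The surfaces consist of three or four copies of the equatorial disc joined by half-catenoidal bridges, and no symmetry is imposed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The general framework}

A free boundary minimal immersion of a compact surface $\Sigma$ into the closed unit ball $\B^3$ is a minimal immersion which takes $\partial\Sigma$ into $\partial\B^3$ and meets that sphere orthogonally. The basic existence problem is to decide which $\Sigma$ admit one. Lawson \cite{Law} solved the analogous problem in the round three-sphere: every closed orientable surface embeds minimally in $\Sph^3$, and every closed nonorientable surface other than the projective plane immerses minimally.

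In the ball the orientable half of the problem is now understood. Fraser--Schoen \cite{FS} produced examples of genus zero through the Steklov eigenvalue problem. Folha--Pacard--Zolotareva \cite{FPZ} joined two copies of the equatorial disc by half catenoids. Kapouleas--Wiygul \cite{KW} joined three copies and obtained surfaces of high genus with connected boundary, and Carlotto--Schulz--Wiygul \cite{CSW} treated any number of copies. Carlotto--Franz--Schulz \cite{CFS} reached every genus with connected boundary by min-max methods. Finally Karpukhin--Kusner--McGrath--Stern \cite{KKMS} realized every orientable type by an embedding.

A nonorientable surface cannot be properly embedded in $\B^3$, so the other half of the problem concerns immersions. Free boundary minimal M\"obius bands exist in $\B^4$ \cite{FS,FSa} and in certain solid tori \cite{Sch}, and every closed nonorientable surface has recently been embedded minimally in $\Sph^4$ \cite{KKMS2}. In $\B^3$, however, the known results are negative. Fern\'andez--Hauswirth--Mira \cite{FHM} asked for a M\"obius band, and Toro Cardona \cite{T1} proved that there is none. In \cite{T2} he pursued the question whether $\B^3$ contains any nonorientable example. He looked for one among the pieces of complete minimal surfaces of finite total curvature and found further obstructions.

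\subsection*{Brief discussion of the results}

We answer this question affirmatively and realize most topological types. Write $\Sigma_{g,b}$ for the connected sum of $g$ projective planes with $b$ open discs removed.

\begin{theorem}[Main Theorem]\label{intro}
There is $N_0$ such that $\Sigma_{g,b}$ admits a smooth free boundary minimal immersion into $\B^3$, without branch points, whenever
\[
g\in\{4,6\}\ \text{ or }\ g\ge8,\qquad b\ge1,\qquad g+b\ge N_0 .
\]
In particular every $g\ge \max(N_0,8)$ occurs with every $b\geq1$. As $g+b\to\infty$ the surfaces converge as varifolds to the equatorial disc, with multiplicity three along even $g$ and four along odd $g$.
\end{theorem}

\begin{remark}
We do not obtain a complete classification. The theorem says nothing about $g\in\{1,2,3,5,7\}$, and it omits finitely many pairs $(g,b)$ among the other genera. By \cite{T1} some exception is necessary.
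\end{remark}

\subsection*{Outline of the approach}

We start from the idea of \cite{KW}. Three copies of the disc are joined by half catenoids centered on the equator. The order of these bridges around the equator governs the number of boundary components, and their sizes are fixed by the vertical forces on the discs. In \cite{KW,CSW} only consecutive discs are joined. We also join the top disc directly to the bottom one, by bridges twice as large which pass through the middle disc. Each bridge reverses the vertical direction of the normal, so a circuit of three bridges reverses orientation.

To prescribe $g$ and $b$ independently we give up all symmetry. We must then balance an unbounded number of bridges, horizontally as well as vertically. The balancing conditions are the critical point equations of a logarithmic energy. This is a boundary version, for several sheets, of the energy which Chu--Stern \cite{CS} introduced for doublings in generic metrics.

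Two difficulties arise. The metric cannot be perturbed to make a critical point nondegenerate. Moreover, bridges attached to opposite sides of the middle disc attract each other, so the energy is unbounded below. We resolve both by placing a large bridge between any two attracting ones. Its repulsion dominates the attraction, and the energy becomes convex, apart from scaling and rotation, jointly in the sizes and the positions.

We then show that a nondegenerate balanced configuration yields a minimal surface. This division of the problem follows Traizet \cite{Tr}, and the use of singular Jacobi fields follows Kapouleas \cite{K}. As in \cite{KW}, a conformal description of the ball makes the boundary condition linear. We couple separate equations on the discs and on the bridges by cutoff functions, as in \cite{dPKW}. All losses in the estimates are powers of the logarithm of the waist radius. Kozyrev \cite{Ko} uses the same bookkeeping to construct orientable surfaces outside the ball with a fixed number of half-catenoidal bridges.

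\subsection*{Organization of the presentation}

Section \ref{nc} collects notation. Section \ref{diag} chooses the order of the bridges, and Section \ref{bal} balances them. Section \ref{gr} defines the family of surfaces in which we look for a solution, and Section \ref{lin} treats the two model linear problems. Section \ref{end} contains the nonlinear estimates and the proof of the main theorem.

\section{Notation and conventions}\label{nc}

Let $D$ be the closed unit disc in $\mathbb C=\R^2$, with coordinate $w=(w_1,w_2)$. A dot denotes the real inner product, and finite-dimensional spaces carry the Euclidean norm. We fix a smooth nonincreasing $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. We write $\|\cdot\|_j$ for the $C^{j,1/2}$ norm.

In Sections \ref{diag} and \ref{bal} the integer $N$ is large, and the positive constants $c,C$ and those in $O(\cdot)$ are independent of $g$ and $b$.

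A set of $m$ points on the unit circle has \emph{discrepancy at most $\Delta$} if every arc $I$ contains $m|I|/2\pi$ of them, up to an error $\Delta$. Koksma's inequality states that the sum of a function over such a set differs from $m$ times its mean by at most $\Delta$ times its total variation.

\section{The bridge diagrams}\label{diag}

\subsection*{Diagrams and their surfaces}

Consider a finite connected directed graph $(V,E)$ without loops, possibly with multiple edges. An edge $e$ has an upper end $e^+$ and a lower end $e^-$. Put $\sigma_{ve}=\pm1$ if $v=e^\pm$, put $\sigma_{ve}=0$ otherwise, and let
\[
\Gamma_{ef}:=\sum_v\sigma_{ve}\sigma_{vf}.
\]
Distinct edges are \emph{adjacent}, written $e\sim f$, if they share a vertex. This happens exactly when $\Gamma_{ef}\ne0$. Sums over $e\sim f$ run over ordered pairs.

A \emph{diagram} is such a graph together with points $p_e=\exp(i\theta_e)$ which are distinct for adjacent edges. We write $d_{ef}$ for the length of the shorter arc from $p_e$ to $p_f$.

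The \emph{surface of the diagram} is made from copies $D_v$ of $D$, one for each vertex. For each $e$ we remove the same small half disc about $p_e$ from $D_{e^+}$ and $D_{e^-}$, and we identify the two new arcs by the identity map. The Euler characteristic is $|V|-|E|$. Each identification is incompatible with the standard orientations of the two discs, so the surface is nonorientable if the graph contains a triangle.

\subsection*{Construction}

Given $g,b$ as in Theorem \ref{intro}, set
\[
n:=\tfrac{g+2}2,\quad N:=n+b-1\quad(g\text{ even}),\qquad\qquad n:=\tfrac{g-1}2,\quad N:=n+b\quad(g\text{ odd}).
\]
Then $N\ge(g+b)/2$, and $n\ge4$ unless $g=4$. The vertices are $P$ (top), $Q$ (bottom), a middle vertex $1$, and, for odd $g$ only, a second middle vertex $2$. The edges are of the following types.
\[
\begin{array}{c|cccc}
\text{type}&\sC&\sA&\sB&\sA'\ (g\text{ odd})\\ \hline
(e^+,e^-)&(P,Q)&(P,1)&(1,Q)&(P,2)\\
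\text{number}&N&\lceil n/2\rceil&\lfloor n/2\rfloor&3
\end{array}
\]

We now choose reference angles $\theta^0_e$ and points $p^0_e$. The edges of type $\sC$ go at the $N$th roots of unity, which cut the circle into $N$ \emph{gaps}. To the edges of type $\sA$ we assign as \emph{targets} equally spaced angles including $2\pi/3$, except that for $n=3$ we use $\pm\pi/3$. To those of type $\sB$ we assign equally spaced angles including $0$. For odd $g$ one edge of type $\sA'$ gets the target $4\pi/3$.

List these $n'\le N$ targets as a nondecreasing sequence $(t_j)_{j\in\mathbb Z}$ with $t_{j+n'}=t_j+2\pi$. It is a union of at most three arithmetic progressions, so $j-l\le N(t_j-t_l)/2\pi+2$ for $l\le j$. Hence the integers
\[
\iota_j:=\max_{l\le j}\bigl(\lfloor Nt_l/2\pi\rfloor+j-l\bigr)
\]
are strictly increasing, with $\iota_{j+n'}=\iota_j+N$ and $|\iota_j-Nt_j/2\pi|\le2$. We place the edge with target $t_j$ at the angle $2\pi(\iota_j+\frac13)/N$.

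For odd $g$ two edges of type $\sA'$ remain. One goes in the gap of the $\sA$ edge with target $2\pi/3$, and the other in the gap of the $\sB$ edge with target $0$. Each is placed two thirds of the way along its gap.

\begin{prop}[Properties of the reference diagram]\label{ref}
\leavevmode
\begin{enumerate}[(i)]
\item The $p_e^0$ are at mutual distances at least $c/N$, and those of each type have discrepancy at most $C$.
\item No gap contains more than one edge at the vertex $1$. No three consecutive gaps all contain an edge of type $\sA$, and the same holds for $\sB$.
\item If $v$ is a middle vertex with $n_v$ edges and $u$ is a unit vector, then
\[
\Bigl|\sum_e\sigma_{ve}p_e^0\Bigr|\le Cn_v/N,\qquad\sum_{e\ni v}(u\cdot p_e^0)^2\ge cn_v .
\]
\item The surface of the diagram is $\Sigma_{g,b}$.
\end{enumerate}
\end{prop}

\begin{proof}
Every edge lies within $C/N$ of its target, and those of type $\sA'$ lie within $C/N$ of the cube roots of unity. This gives (i) and (iii), since the signed sums of the exact positions vanish. The span of three consecutive targets of type $\sA$ contains a target of type $\sB$ in its interior, and vice versa. This gives (ii).

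For (iv), attach the bridges of type $\sC$ first. The boundary then consists of one loop for each gap and one circle for each middle disc. Each further edge attaches a band between the loop of its gap and one of these circles. For even $g$ each of the $n$ bands merges two different boundary components, leaving $N+1-n=b$.

For odd $g$ attach last the $\sA'$ edge which shares a gap with a $\sB$ edge. Each of the other $n+2$ bands merges two components, leaving $N-n=b$. The last band has both ends on one component. An oriented boundary curve reverses its angular direction whenever it crosses a bridge. Orient this component clockwise along $\partial D_1$. In the gap containing $\sA$ and $\sA'$ it runs counterclockwise along $\partial D_P$, so it runs clockwise along $\partial D_2$. In the gap of the last band it runs counterclockwise along $\partial D_Q$, hence clockwise along $\partial D_P$. The last band therefore joins two clockwise arcs. It is incompatible with the orientation of the curve, and so it does not change the number of components.

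The Euler characteristic is $3-N-n$ for even $g$ and $1-N-n$ for odd $g$. Both equal $2-g-b$. Finally $P,1,Q$ span a triangle.
\end{proof}

\section{The balanced configurations}\label{bal}

\subsection*{The energy}

To a diagram we add weights $q_e>0$, tilts $a_v\in\R^2$, and a number $L$. The bridge $e$ will have waist radius $q_e\exp(-L)$. We fix a vertex $v_0$ and always take $a_{v_0}=0$. Define the even periodic function
\begin{equation}\label{k}
k(t):=\cos t+\sum_{j\ge2}\frac{\cos jt}{j-1}
=\Bigl(1-\log\bigl(2\sin\tfrac t2\bigr)\Bigr)\cos t+\frac{t-\pi}2\sin t\qquad(0<t<2\pi).
\end{equation}
For an even periodic function $\kappa$ put $I_\kappa:=\sum_{e\sim f}\Gamma_{ef}q_eq_f\,\kappa(\theta_e-\theta_f)$. The \emph{torques} and the \emph{energy} are
\begin{equation}\label{H}
\begin{aligned}
T_v&:=\sum_e\sigma_{ve}q_ep_e,\\
\cH(q,\theta,a)&:=2L|q|^2-\tfrac12q\cdot\Gamma q+\sum_eq_e^2\Bigl(3+2\log\frac2{q_e}\Bigr)+I_k-2\sum_va_v\cdot T_v .
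\end{aligned}
\end{equation}
The geometric meaning of $\cH$ is given by Lemma \ref{forces}.

\begin{defn}\label{balanced}
The configuration is \emph{$\Lambda$-balanced} if
\begin{enumerate}[(i)]
\item $(q,\theta,a)$ is a critical point of $\cH$;
\item $|E|$, $q_e$, $1/q_e$, $|a_v|$, and $1/d_{ef}$ for $e\sim f$ are all at most $L^\Lambda$;
\item for some edge $e_0$, the Hessian of $\cH$ with $\theta_{e_0}$ held fixed has an inverse of norm at most $L^\Lambda$.
\end{enumerate}
\end{defn}

For the rest of this section we use the graph of Section \ref{diag}, with $v_0=Q$. Let $q_e^0:=2$ for type $\sC$ and $q_e^0:=1$ otherwise. Set $\lambda:=2N+n/2$ and $M:=\lambda\,\mathrm{Id}-\Gamma$. We claim that
\begin{equation}\label{M}
(Mq^0)_e=O(1),\qquad x\cdot Mx\ge-C|x|^2,\qquad x\cdot Mx\ge\tfrac N2|x|^2-C(x\cdot q^0)^2 .
\end{equation}
Indeed $\Gamma=\sigma^T\sigma$ has the same nonzero eigenvalues as the graph Laplacian $\sigma\sigma^T$. Up to a bounded matrix, the latter is the Laplacian of a triangle with edge multiplicities $N,n/2,n/2$, whose eigenvalues are $\lambda$, $3n/2$ and $0$. The eigenvector for $\lambda$ is $h=\mathbf 1_P-\mathbf 1_Q$, and $q^0=\sigma^Th$. This gives the first claim. Since $\lambda-3n/2\ge N$, one eigenvalue of $M$ is $O(1)$ and the others are at least $N-C$. By the first claim, $q^0/|q^0|$ is within $C/N$ of a lowest unit eigenvector. As $|q^0|^2\ge4N$, the other two claims follow.

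Put $\eta:=N^{-1/10}$ and take $\theta_e^0\in[0,2\pi)$. Let $K$ be the compact convex set of $(q,\theta)$ such that
\[
|q_e-q_e^0|\le\eta,\qquad|\theta_e-\theta_e^0|\le\eta,\qquad\sum_e(\theta_e-\theta_e^0)=0,
\]
and $N^{-10}\le\theta_e-\theta_f\le2\pi-N^{-10}$ whenever $e\sim f$ and $\theta_e^0>\theta_f^0$. Throughout $K$ each edge stays between the same two edges of type $\sC$, and the surface of the diagram is $\Sigma_{g,b}$. On $K$ we study
\[
\cE(q,\theta):=\tfrac12q\cdot Mq+\sum_eq_e^2\Bigl(3+2\log\frac2{q_e}\Bigr)+I_k .
\]

Suppose that $(q,\theta)\in K$ and $\max_e|\theta_e-\theta^0_e|\le\eta'$, where $\eta'\ge1/N$. Then the points of each type have discrepancy $O(\eta'N)$. Apply Koksma's inequality to $k$, modified to be constant on $|t|\le N^{-10}$. Since $k$ has mean zero, we obtain for each $e$
\begin{equation}\label{kok}
\sum_{f\ne e}\Gamma_{ef}q_f^0\,k(\theta_e-\theta_f)=O(\eta'N\log N).
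\end{equation}

\subsection*{Repulsion and convexity}

\begin{lemma}[The large bridges dominate the attraction]\label{dom}
Let $(q,\theta)\in K$, and let $S_{ef}=S_{fe}\ge0$ be given for $e\sim f$. Suppose that $S_{ef}\le S_{eo}+S_{of}$ whenever $e,f,o$ have types $\sA,\sB,\sC$ and $p_o$ lies on the shorter arc from $p_e$ to $p_f$. Then
\[
\sum_{e\sim f}\Gamma_{ef}q_eq_fS_{ef}\ge\frac16\sum_{e\sim f}S_{ef}.
\]
\end{lemma}

\begin{proof}
Let $X$ be the sum of $S$ over the pairs of types $\{\sA,\sB\}$. Let $Y$ be the sum over the pairs of types $\{\sA,\sC\}$ and $\{\sB,\sC\}$. Up to $O(\eta)$, the coefficient $\Gamma_{ef}q_eq_f$ equals $-1$ for the former pairs, equals $2$ for the latter, and is at least $1$ for all other adjacent pairs.

For a pair counted in $X$, the shorter arc contains $l\ge1$ edges of type $\sC$. If $l$ is odd, apply the hypothesis with the middle one. If $l$ is even, average it over the two middle ones. Now fix a pair $(e,o)$ counted in $Y$, where $o$ is the $j$th edge of type $\sC$ counted from $e$. This pair is used only when $l=2j-2$, $2j-1$ or $2j$, with weights $\frac12,1,\frac12$. These values of $l$ correspond to three consecutive gaps for the partner of $e$. By Proposition \ref{ref}(ii) the total weight is at most $\frac32$. Thus $X\le\frac32Y$, which gives $2Y-X\ge\frac15(X+Y)$.
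\end{proof}

Next we split $k$ into a convex part of short range and a positive definite part, in the manner of Ewald summation. For $0<\delta<1$ and $|t|\le\pi$ put
\[
k_\delta(t):=\int_0^\infty\Bigl(1-\frac{|t|}s\Bigr)_+\chi(s/\delta)\,\frac{ds}s,\qquad k^\delta:=k-k_\delta+\delta .
\]
The function $k_\delta$ is nonnegative and nonincreasing in $|t|$, and its mean is at most $\delta$. For $t>0$,
\begin{equation}\label{kd}
|k_\delta'(t)|\le\chi(t/\delta)/t,\qquad k_\delta''(t)=\chi(t/\delta)/t^2 .
\end{equation}
Its $j$th cosine coefficient is
\[
\frac2\pi\int_0^\infty\frac{1-\cos js}{j^2s^2}\,\chi(s/\delta)\,ds\le\frac1j .
\]
By \eqref{k}, therefore, $k^\delta$ has nonnegative Fourier coefficients. For $|t|\le\delta$ we have $k_\delta=\log(\delta/|t|)+C_1+C_2|t|/\delta$, with constants $C_1,C_2$ depending only on $\chi$. So $k^\delta$ is Lipschitz, with $k^\delta(0)=\log(1/\delta)+O(1)$. Away from $0$ it is smooth, with second derivative $O(1+|\log|t||)$ for fixed $\delta$.

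For a continuous even $\kappa$ with Fourier coefficients $\hat\kappa_j\ge0$ we have
\begin{equation}\label{pd}
I_\kappa+2\kappa(0)|q|^2=\sum_v\sum_{j\in\mathbb Z}\hat\kappa_j|Z_{vj}|^2,\qquad Z_{vj}:=\sum_e\sigma_{ve}q_ep_e^j .
\end{equation}
Take $\delta=1/N$. Lemma \ref{dom} gives $I_{k_\delta}\ge0$, and \eqref{pd} gives $I_{k^\delta}\ge-CN\log N$. The constant $\delta$ contributes $O(N)$. Together with \eqref{M} this yields
\begin{equation}\label{low}
\cE\ge-CN\log N\quad\text{on }K.
\end{equation}

\begin{lemma}[Convexity]\label{convex}
At each point of $K$, the second derivative of $\cE$ in a direction $(x,\xi)$ with $\sum_e\xi_e=0$ satisfies
\[
D^2\cE(x,\xi)\ge cN(|x|^2+|\xi|^2)-C(x\cdot q^0)^2 .
\]
\end{lemma}

\begin{proof}
Write $\xi_{ef}=\xi_e-\xi_f$. With $\kappa$ and its derivatives evaluated at $\theta_e-\theta_f$,
\begin{equation}\label{D2}
D^2I_\kappa(x,\xi)=\sum_{e\sim f}\Gamma_{ef}\bigl(2x_ex_f\kappa+4x_eq_f\kappa'\xi_{ef}+q_eq_f\kappa''\xi_{ef}^2\bigr).
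\end{equation}

\emph{The part of short range.} Put $S_{ef}:=\chi(d_{ef}/\delta)\xi_{ef}^2/d_{ef}^2$ and $S:=\sum_{e\sim f}S_{ef}$. These numbers satisfy the hypothesis of Lemma \ref{dom}, because $\chi$ is monotone and $\xi_{ef}/d_{ef}$ is a convex combination of $\xi_{eo}/d_{eo}$ and $\xi_{of}/d_{of}$. So for $\kappa=k_\delta-\delta$ the last terms in \eqref{D2} sum to at least $S/6$.

For $N$ large in terms of $\delta$, at most $C\delta N$ points lie within $2\delta$ of a given $p_e$. Koksma's inequality also gives $\sum_{f:f\sim e}k_\delta(d_{ef})\le C\delta N$. By \eqref{kd} and the Cauchy--Schwarz inequality,
\[
D^2I_{k_\delta-\delta}(x,\xi)\ge S/12-C\delta N|x|^2 .
\]
Fix $\delta$ so that the last term is at most $N|x|^2/8$ in absolute value. Constants may now depend on $\delta$.

\emph{A Poincar\'e inequality.} Divide the circle into arcs $J$ of length between $\delta/4$ and $\delta/2$. Each contains at least $cN$ edges of type $\sC$. Let $\bar\xi_J$ be the average of $\xi$ over these. An edge of type $\sC$ is adjacent to every other edge. Hence the sum of $(\xi_e-\bar\xi_J)^2$ over all $e$ in $J$ and in its two neighbors is at most $CS/N$. In particular neighboring averages differ by at most $C\sqrt S/N$. Since $\sum\xi_e=0$, it follows that $N|\xi|^2\le CS$. Treating the pairs with $d_{ef}>\delta$ by this bound, we get
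\begin{equation}\label{poin}
N|\xi|^2+\sum_{e\sim f}\xi_{ef}^2/d_{ef}^2\le CS .
\end{equation}

\emph{The positive definite part.} Let $\kappa$ be the convolution of $k^\delta$ with an even nonnegative mollifier, supported in $[-s,s]$, whose Fourier transform is nonnegative. As $s\to0$,
\[
\sup_{0<|t|\le\pi}|t|^j\,\bigl|(k^\delta-\kappa)^{(j)}(t)\bigr|\to0\qquad(j=0,1,2).
\]
Indeed the convergence is uniform, and it is smooth away from $0$. The first derivatives are uniformly bounded. Finally $|\kappa''|\le C/s$ for $|t|\le2s$, and $|\kappa''|\le C(1+|\log|t||)$ elsewhere. By \eqref{D2} and \eqref{poin} we can therefore fix $s$, independently of $N$, so that
\[
|D^2I_{k^\delta-\kappa}(x,\xi)|\le N|x|^2/8+S/24 .
\]

For $I_\kappa$ we differentiate \eqref{pd} and use $D^2|Z|^2\ge-2|Z||D^2Z|$. We have $D^2Z_{v0}=0$. For $j\ne0$, Koksma's inequality gives $|Z_{vj}|\le C|j|\eta N$, while $|D^2Z_{vj}|\le Cj^2(|x|^2+|\xi|^2)$. Since $\kappa$ is smooth,
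\[
D^2I_\kappa(x,\xi)\ge-C\eta N(|x|^2+|\xi|^2).
\]
The middle term of $\cE$ has bounded Hessian. Adding the estimates and using \eqref{M} and \eqref{poin} completes the proof.
\end{proof}

\subsection*{Existence and nondegeneracy}

\begin{prop}[Balancing]\label{exist}
There is a constant $\Lambda$ such that for all large $N$ the graph of Section \ref{diag} carries a $\Lambda$-balanced configuration with $(q,\theta)\in K$ and $N/3\le L\le N$.
\end{prop}

\begin{proof}
\emph{Step 1: a constrained minimizer.} We first correct $q^0$ so that the torques vanish at $\theta^0$. For each middle vertex $v$, add $\sigma_{ve}u_v\cdot p_e^0$ to $q_e^0$. By Proposition \ref{ref}(iii), some $u_v=O(1/N)$ makes $T_v=0$. The torque $T_P$ is then $O(1)$, and we remove it by adding $u\cdot p_e^0$ on the edges of type $\sC$, with $u=O(1/N)$. Since $\sum_vT_v=0$, all torques now vanish. After rescaling, the weights have norm $|q^0|$, and each differs from $q^0_e$ by $O(1/N)$.

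By \eqref{M} and \eqref{kok}, $\cE\le CN\log N$ both at this point and at $(q^0,\theta^0)$. Let $(q,\theta)=(q^0+x,\theta^0+\xi)$ minimize $\cE$ on
\[
K\cap\{|q|=|q^0|,\ T_v=0\text{ for all }v\}.
\]
We have $x\cdot q^0=-|x|^2/2$, so $(x\cdot q^0)^2\le C\eta^2N|x|^2$. Apply Lemma \ref{convex} along the segment from $(q^0,\theta^0)$ to $(q,\theta)$, and \eqref{low} at its midpoint. This gives
\begin{equation}\label{l2}
|x|^2+|\xi|^2\le C\log N .
\end{equation}
If some $|\xi_e|$ exceeded $N^{-1/4}$, the ordering would force $|\xi_o|\ge N^{-1/4}/2$ for at least $cN^{3/4}$ edges $o$ of type $\sC$, contradicting \eqref{l2}. Hence $\max|\xi_e|\le N^{-1/4}<\eta$.

\emph{Step 2: the multipliers and the weights.} By the Fritz John multiplier rule there is $(\mu_0,\mu,a)\ne0$, with $\mu_0\in\{0,1\}$ and $a_Q=0$, such that
\begin{equation}\label{lag}
\mu_0\cE+\tfrac\mu2|q|^2-2\sum_va_v\cdot T_v
\end{equation}
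has nonnegative derivative at $(q,\theta)$ in every direction pointing into $K$. By \eqref{M}, \eqref{l2}, and \eqref{kok} with $\eta'=N^{-1/4}$, its derivative in $q_e$ is
\[
G_e=\mu_0\bigl(\lambda x_e+O(\eta^2N)\bigr)+\mu q_e-2(a_{e^+}-a_{e^-})\cdot p_e .
\]
Thus $G_e=0$ if $|x_e|<\eta$, and $x_eG_e\le0$ in any case. By \eqref{l2} there are three edges of type $\sC$, within $1/10$ of the three cube roots of unity, with $|x_e|\le\eta^2$. Their equations give $|\mu|+|a_P|\le C\mu_0\eta^2N$.

Let $v$ be a middle vertex with $a_v\ne0$. Put $u=a_v/|a_v|$, and $y_e=\sigma_{ve}x_e$ for $e\ni v$. Then
\[
\sigma_{ve}G_e=\mu_0\lambda y_e-2a_v\cdot p_e+O(\mu_0\eta^2N).
\]
From $T_v=0$, Proposition \ref{ref}(iii) and Step 1,
\begin{equation}\label{tq}
\sum_{e\ni v}y_e\,u\cdot p_e=O(\eta^2n_v),\qquad\sum_{e\ni v}(u\cdot p_e)^2\ge cn_v .
\end{equation}
If $\mu_0=0$, then such a vertex $v$ exists, and $y_e\,u\cdot p_e=\eta|u\cdot p_e|$ for all $e\ni v$. This contradicts \eqref{tq}, so $\mu_0=1$. Consequently $y_e$ equals, up to $O(\eta^2)$, the truncation of $2a_v\cdot p_e/\lambda$ to $[-\eta,\eta]$. Hence
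\[
y_e\,u\cdot p_e\ge\min(2|a_v|/\lambda,\eta)\,(u\cdot p_e)^2-C\eta^2,
\]
and \eqref{tq} bounds $|a_v|$. Altogether
\begin{equation}\label{mult}
|\mu|+|a|\le C\eta^2N .
\end{equation}
Now $G_e=\lambda x_e+O(\eta^2N)$ for every edge, so $x_eG_e\le0$ forces $|x_e|<\eta$.

\emph{Step 3: separation.} Let $d$ be the least of the $d_{ef}$ with $e\sim f$. Choose a point $p_*$, different from all $p_e$, inside an arc realizing $d$. Choose another point $p_{**}$ at distance at least $c/N$ from all $p_e$. Move with unit speed, counterclockwise, those $p_e$ which lie on the counterclockwise arc from $p_*$ to $p_{**}$.

After we subtract a rigid rotation, this direction points into $K$. The rotation does not affect the derivative of \eqref{lag}, because the torques vanish. Put $S_{ef}=1/d_{ef}$ if the shorter arc from $p_e$ to $p_f$ contains $p_*$, and $S_{ef}=0$ otherwise. We have $k'(t)=-1/t+O(1)$ on $(0,\pi]$, and an arc containing $p_{**}$ has length at least $c/N$. So Lemma \ref{dom} gives
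\[
0\le-\sum_{e\sim f}\Gamma_{ef}q_eq_fS_{ef}+CN^3\le-\frac1{6d}+CN^3 .
\]
Thus $d\ge cN^{-3}$, and none of the inequalities defining $K$ is an equality. With $4L:=\lambda+\mu$ the function \eqref{lag} is $\cH$. We have therefore found a critical point satisfying Definition \ref{balanced}(ii), with $N/3\le L\le N$.

\emph{Step 4: nondegeneracy.} Let $\mathbf H$ be the Hessian of $\cH$ at this point, and now let $(x,\xi,a')$ denote an arbitrary variation. The norm of $\mathbf H$ is bounded by a power of $N$. By rotation invariance $(0,\mathbf 1,ia)$ is a null vector. So it suffices to bound the inverse of $\mathbf H$ on $\{\sum\xi_e=0\}$ instead of $\{\xi_{e_0}=0\}$.

The identity $\cH(sq,\theta,sa)=s^2\cH(q,\theta,a)-2s^2|q|^2\log s$ gives
\[
\mathbf H\bigl((q,0,a),(x,\xi,a')\bigr)=-4\,q\cdot x .
\]
Hence $\mathbf H$ takes the value $-4|q|^2$ on $(q,0,a)$, and this vector is $\mathbf H$-orthogonal to $\{q\cdot x=0\}$. On the latter subspace $\mathbf H$ has the block form $\left(\begin{smallmatrix}A&B^T\\B&0\end{smallmatrix}\right)$, where $B$ is the derivative of $-2(T_v)_{v\ne Q}$.

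There \eqref{l2} gives $(x\cdot q^0)^2\le C|x|^2\log N$. So $A\ge cN$, by Lemma \ref{convex} and \eqref{mult}. The corrections of Step 1, with $p_e$ in place of $p_e^0$, provide a bounded right inverse for $B$. They may be projected to $\{q\cdot x=0\}$, because rescaling $q$ keeps the torques zero. Thus $BA^{-1}B^T\ge c/\|A\|$, and the inverse of the block matrix is bounded by a fixed power of $N$.
\end{proof}

\section{Graphs over the discs and the bridges}\label{gr}

From now on we fix $\Lambda$ and consider an arbitrary $\Lambda$-balanced configuration $X^*=(q^*,\theta^*,a^*)$, with $L$ large in terms of $\Lambda$. We set
\[
\eps:=\exp(-L),\qquad\varrho:=\eps^{1/10}.
\]
We write $A\lesssim B$ if $|A|\le L^CB$, with $C$ depending only on $\Lambda$. Such factors are absorbed by any positive power of $\eps$.

\subsection*{Coordinates on the ball}

Put $\beta:=(1+|w|^2)/2$ and $\Omega:=(\beta\cosh z+1-\beta)^{-1}$. The bispherical coordinates
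\[
D\times\R\ni(w,z)\longmapsto\Omega\,(w,\beta\sinh z)
\]
parametrize $\B^3$ without its poles, and the Euclidean metric becomes $\Omega^2(|dw|^2+\beta^2dz^2)$. Hence a graph $z=u(w)$ meets $\partial\B^3$ orthogonally exactly when $u$ satisfies the Neumann condition on $\partial D$. Equivalently, $U=\beta u$ satisfies the Robin condition $\partial_{|w|}U=U$.

The mean curvature of the graph, for the upward normal, is
\[
\cM(u)=\cL u+\cQ(u),\qquad\cL u:=\Delta(\beta u).
\]
The operator $\cM$ is quasilinear and odd in $u$, so $\cQ$ vanishes to third order.

Near a point $p_e\in\partial D$ we write $w=p_e\exp(-s+iy)$ and $(s,y)=r(\cos\vartheta,\sin\vartheta)$, with $|\vartheta|\le\pi/2$. We write $r_e$ for $r$ when necessary. In the coordinates $(s,y,z)$ the metric is diagonal and independent of $y$, and it equals $ds^2+dy^2+dz^2$ where $s=z=0$. The field $\partial_y$ generates the rotations about the vertical axis.

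\subsection*{The singular solutions}

Fix a smooth $W:D\to\R^2$ equal to $\frac12(w-w/|w|^2)$ for $|w|\ge\frac12$. Then $\Delta W$ is supported in $\{|w|\le\frac12\}$, and on $\partial D$ we have $W=0$ and $\partial_{|w|}W=w$. Green's identity gives
\begin{equation}\label{W}
\int_Dw_j\,\Delta W_l=\pi\delta_{jl}.
\end{equation}
For $p\in\partial D$ put
\[
G_p(w):=\tfrac12+\operatorname{Re}\bigl(\zeta\log(1-\zeta)-\zeta\bigr)-p\cdot W(w),\qquad\zeta:=w\bar p .
\]
The operator $\zeta\partial_\zeta-1$ sends the expression in parentheses to $-\zeta^2/(1-\zeta)$, whose real part on $\partial D$ is $w\cdot p$. So $G_p$ satisfies the Robin condition away from $p$. Moreover
\begin{equation}\label{G}
\Delta G_p=-p\cdot\Delta W,\qquad G_p(p\exp(it))=\tfrac12-k(t),\qquad G_p/\beta=\log r-\tfrac12+O(r|\log r|).
\end{equation}
The last expansion may be differentiated with respect to $r\partial_r$ and $\partial_\vartheta$.

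\subsection*{The family of surfaces}

Let $Z:=[-L,L]\times[-\frac\pi2,\frac\pi2]$, with coordinates $(t,\vartheta)$. Our unknowns are
\begin{itemize}
\item parameters $X=(q,\theta,a)$, with $\theta_{e_0}=\theta^*_{e_0}$ and $a_{v_0}=0$;
\item functions $\phi_e$ on $Z$, with $\partial_\vartheta\phi_e=0$ on $\vartheta=\pm\frac\pi2$;
\item functions $\psi_v$ on $D$, satisfying the Neumann condition.
\end{itemize}
They range over the convex set
\begin{equation}\label{ball}
\cB:=\bigl\{|X-X^*|\le\eps^{2/5},\quad\|\phi_e\|_2\le\eps^{19/10},\quad\|\psi_v\|_2\le\eps^{3/2}\bigr\}.
\end{equation}

Given a point of $\cB$, set $\tau_e:=\eps q_e$ and
\[
u_v:=\frac\eps\beta\Bigl(\sum_e\sigma_{ve}q_eG_{p_e}+a_v\cdot w\Bigr)+\psi_v .
\]
For $v=e^\pm$ we abbreviate $\sigma=\sigma_{ve}$ and $\tau=\tau_e$. We define a constant $R_{ve}$ and a function $h_{ve}$, vanishing at $p_e$, by
\[
u_v=R_{ve}+\sigma\tau\log(2r/\tau)+h_{ve}.
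\]
Near $p_e$ on the disc $D_v$ we also use the coordinate $t=\sigma\arcosh(r/\tau)$, so that $r=\tau\cosh t$. The region $\tau\le r\le4\varrho$ lies within $Z$. By a \emph{local} norm we mean one taken in the coordinates $(t,\vartheta)$ over a $t$-interval of unit length.

The other poles of $u_v$ are at distance at least $L^{-\Lambda}/2$ from $p_e$. So \eqref{G} gives
\begin{equation}\label{h}
R_{ve}\lesssim\eps,\qquad\|h_{ve}\|_2\lesssim\eps r\quad\text{locally on }\tau\le r\le4\varrho .
\end{equation}

The model bridge and its unit normal for the flat metric in $(s,y,z)$ are
\[
\Phi_e:=(\tau\cosh t\cos\vartheta,\ \tau\cosh t\sin\vartheta,\ R_{e^+e}+\tau t),\qquad
\nu:=(-\sech t\cos\vartheta,\,-\sech t\sin\vartheta,\,\tanh t).
\]
Put $\omega:=1-\chi(2|t|)$, $Y:=(1-\omega)\nu+\omega\sgn(t)\partial_z$, and $\hat\phi_e:=\phi_e/(Y\cdot\nu)$. Note that $Y\cdot\nu\ge\tanh\frac12$. The \emph{core} of the bridge $e$ is the surface
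\begin{equation}\label{core}
\Phi_e+(\omega\sigma h_{ve}+\hat\phi_e)\,Y,\qquad|t|\le2,
\end{equation}
where $v=e^\pm$ for $\pm t>0$. The \emph{sheet} $v$ is the graph of
\begin{equation}\label{sheet}
\tilde u_v:=u_v+\sum_e\sigma_{ve}\chi_e\,(\kappa_e+\hat\phi_e),\qquad
\chi_e:=\chi(r_e/\varrho),\qquad\kappa_e:=\tau\arcosh\frac r\tau-\tau\log\frac{2r}\tau,
\end{equation}
over the part of $D$ where $r_e\ge\tau_e\cosh1$ for all $e\ni v$. There $\|\kappa_e\|_2\lesssim\eps^3/r^2$ locally.

Each sheet satisfies the Neumann condition. Each core lies in $\{s\ge0\}$ and meets $\{s=0\}$ exactly at $\vartheta=\pm\frac\pi2$, where its $\vartheta$ derivative is parallel to $\partial_s$. So all these pieces meet $\partial\B^3$ orthogonally.

On $1\le t\le2$ the core coincides with the sheet $e^+$. On $-2\le t\le-1$ it is the translate in $z$ of the sheet $e^-$ by the \emph{mismatch}
\[
m_e:=R_{e^+e}-R_{e^-e}.
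\]
When all $m_e$ vanish, the pieces therefore form an immersion of the surface of the diagram. The other sheets play no role near the bridge $e$, and they may cross it.

\section{The linearized problem}\label{lin}

The Jacobi operator of $\Phi_e$ in the flat metric is $r^{-2}J$, where
\[
J:=\partial_t^2+\partial_\vartheta^2+2\sech^2t .
\]
Put $\hat w:=\chi(2|t|)\sin\vartheta$. Both lemmas below hold for any H\"older exponent in $(0,1)$.

\begin{lemma}[The model problem on a bridge]\label{lincat}
Let $f$ be a H\"older function on $\R\times[-\frac\pi2,\frac\pi2]$ supported in $Z$. There are $\phi$ and $\ell\in\R$, depending linearly on $f$, such that on $Z$
\[
J\phi=f+\ell\hat w,\qquad\partial_\vartheta\phi|_{\vartheta=\pm\pi/2}=0,\qquad\|\phi\|_2+|\ell|\le CL^2\|f\|_0 .
\]
\end{lemma}

\begin{proof}
Choose $\ell$ so that $f+\ell\hat w$ is orthogonal to $\sech t\sin\vartheta$. Expand this function as $\sum_{j\ge0}f_j(t)\cos j(\vartheta+\frac\pi2)$.

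For $j=0$, solve with zero initial data at $t=0$. The homogeneous solutions are $\tanh t$ and $t\tanh t-1$, so $|\phi_0|\le C(1+t^2)\sup|f|$. For $j=1$ take
\[
\phi_1(t)=\sech t\int_0^t\cosh^2t'\int_{-\infty}^{t'}f_1(t'')\sech t''\,dt''\,dt' .
\]
By the choice of $\ell$ the inner integral is at most $C\sech t'\sup|f|$ in absolute value, so $|\phi_1|\le C\sup|f|$. For $j\ge2$ the maximum principle gives a bounded solution with $|\phi_j|\le\sup|f_j|/(j^2-2)$.

The series converges locally uniformly to a weak solution on the full cylinder, even across $\vartheta=\pm\frac\pi2$. Interior Schauder estimates complete the proof.
\end{proof}

\begin{lemma}[The model problem on a disc]\label{lindisc}
For each H\"older function $f$ on $D$ there are $\psi$ and $\alpha\in\R^2$, depending linearly on $f$, such that $\psi$ satisfies the Neumann condition and
\[
\cL\psi=f+\alpha\cdot\Delta W,\qquad\|\psi\|_2+|\alpha|\le C\|f\|_0 .
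\]
\end{lemma}

\begin{proof}
For $\beta\psi$ this is the Poisson equation with the Robin condition. That problem is self-adjoint, and its kernel is spanned by $w_1$ and $w_2$. By \eqref{W} a unique $\alpha$ makes the right-hand side orthogonal to the kernel. The Fredholm alternative and the Schauder estimates now apply.
\end{proof}

\section{The main theorem}\label{end}

\subsection*{The nonlinear terms and the forces}

Define
\[
\mathcal N_e:=\cL(\kappa_e+\hat\phi_e)+\sigma\cQ(\tilde u_v),\qquad
\cO_v:=\sum_e\sigma_{ve}[\cL,\chi_e](\kappa_e+\hat\phi_e)+\Bigl(1-\sum_{e\ni v}\chi_e\Bigr)\cQ(\tilde u_v).
\]
The first is defined where $|t|\ge1$ and $r\le4\varrho$. The second vanishes where $r_e\le\varrho$, and we extend it by zero to all of $D$. By \eqref{G} and \eqref{sheet},
\begin{equation}\label{split}
\cM(\tilde u_v)=\cL\psi_v+\cO_v-\eps T_v\cdot\Delta W+\sum_e\sigma_{ve}\chi_e\mathcal N_e .
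\end{equation}
Let $H_e$ be the mean curvature of the core for the normal close to $\nu$, and put
\[
\cI_e:=r^2\bigl(\chi(|t|)H_e+(1-\chi(|t|))\mathcal N_e\bigr)\qquad\text{on }\{r\le4\varrho\}\subset Z .
\]

\begin{lemma}[Estimate of the errors]\label{err}
On $\cB$ we have $\|\cI_e-J\phi_e\|_0\lesssim\eps^2$ and $\|\cO_v\|_0\lesssim\eps^{8/5}$.
\end{lemma}

\begin{proof}
\emph{The core.} Dilate by $1/\tau$ about $(0,0,R_{e^+e})$. On a ball of fixed radius the rescaled metric differs from the flat one by $\lesssim\eps$ in $C^3$. By \eqref{h} the term $\omega\sigma h_{ve}$ in \eqref{core} has norm $\lesssim\eps^2$. The catenoid is minimal for the flat metric, so Taylor's theorem gives
\[
\|r^2H_e-J\phi_e\|_0\lesssim\eps^2+\|\phi_e\|_2^2/\eps\lesssim\eps^2 .
\]

\emph{The region $|t|\ge1$.} Here all norms are local. Let $\cM_0=\Delta_0+\cQ_0$ be the mean curvature operator for graphs in the flat metric in $(s,y,z)$. Write
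\[
\cM(u)=A^{jl}(s,u,\nabla u)u_{jl}+B(s,u,\nabla u).
\]
Then $A$ is even and $B$ is odd in $(u,\nabla u)$, and $A(0,0,\cdot)$ is the coefficient of $\cM_0$. For bounded $\nabla u$ it follows that
\[
|\cQ(u)-\cQ_0(u)|\le C\bigl(s|\nabla u|^2+|u||\nabla u|+u^2\bigr)|\nabla^2u|+C(|u|+|\nabla u|)^3,
\]
with the corresponding H\"older bound. Consider functions $u,u'$ of norm $\lesssim\eps$ whose gradients in $(s,y)$ have bounded local $C^{1,1/2}$ norm, and any function $f$. Then
\begin{equation}\label{three}
\begin{gathered}
\|r^2(\cQ-\cQ_0)(u)\|_0\lesssim\eps^3/r,\qquad
\|r^2(\cL-\Delta_0)f\|_0\lesssim r\|f\|_2,\\
\|r^2(\cQ_0(u)-\cQ_0(u'))\|_0\lesssim\eps^2r^{-2}\|u-u'\|_2 .
\end{gathered}
\end{equation}

Take $u=\sigma\tilde u_v$, $u'=\sigma R_{ve}+\tau\arcosh(r/\tau)+\hat\phi_e$, and $f=\kappa_e+\hat\phi_e$. By \eqref{ball} and \eqref{h}, the difference $u-u'=\sigma h_{ve}-(1-\chi_e)f$ has norm $\lesssim\eps r$. Since $\eps\lesssim r\le4\varrho$, all three right-hand sides in \eqref{three} are $\lesssim\eps^2$. Also $\Delta_0f=\Delta_0u'$. Hence $\|r^2\mathcal N_e-r^2\cM_0(u')\|_0\lesssim\eps^2$.

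The function $u'$ is a perturbation of an exact catenoid whose normal component is $\phi_e$. Therefore
\[
\|r^2\cM_0(u')-J\phi_e\|_0\lesssim\|\phi_e\|_2^2/r\lesssim\eps^2 .
\]

\emph{The discs.} On the support of $\cO_v$ the distance from the poles of $u_v$ is at least of order $\varrho$. Each derivative therefore costs at most a factor $\lesssim\varrho^{-1}$, and
\[
\|\cO_v\|_0\lesssim\varrho^{-3}(\eps^{19/10}+\eps^3\varrho^{-2})\lesssim\eps^{8/5}.\qedhere
\]
\end{proof}

Put $r_0:=L^{-\Lambda}/10$. The \emph{horizontal force} $F_e$ is the sum of the fluxes of the Killing field $\partial_y$ across the two curves $\{r_e=r_0\}$ on the sheets $e^\pm$. The conormals point away from the bridge.

\begin{lemma}[Mismatch and force as derivatives of the energy]\label{forces}
On $\cB$,
\[
\frac{2m_e}\eps+\frac{\partial\cH}{\partial q_e}(X)\lesssim\eps^{1/2},\qquad
\frac{2F_e}{\pi\eps^2}-\frac{\partial\cH}{\partial\theta_e}(X)\lesssim\eps^{1/2}.
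\]
\end{lemma}

\begin{proof}
By \eqref{G}, up to the values of $\psi_{e^\pm}/\eps$ at $p_e$,
\[
\frac{m_e}\eps=-q_e\Bigl(1+2L+2\log\frac2{q_e}\Bigr)+\sum_{f\ne e}\Gamma_{ef}q_f\bigl(\tfrac12-k(\theta_e-\theta_f)\bigr)+(a_{e^+}-a_{e^-})\cdot p_e .
\]
By \eqref{H} the right-hand side is $-\frac12\partial\cH/\partial q_e$.

The area integrand of a graph in the coordinates $(s,y)$ is
\[
\mathcal A=\exp(-2s)+\mathcal A_2+O\bigl((|u|+|\nabla u|)^4\bigr),\qquad
\mathcal A_2=\tfrac12\beta^2|\nabla u|^2-\exp(-2s)\beta u^2 .
\]
The flux of $\partial_y$ across a semicircle $\{r=\text{const}\}$ with outward unit normal $\mathbf n$ is
\[
\int\bigl(\mathcal A\,\mathbf n_y-u_y\,\mathcal A_{\nabla u}\cdot\mathbf n\bigr)\,r\,d\vartheta .
\]
The term of order zero vanishes by parity in $y$. At $r=r_0$ we have $\tilde u_v=u_v$. So, up to an error $\lesssim\eps^{5/2}$, the flux on the sheet $v$ is
\[
\int\bigl(\mathcal A_2\,\mathbf n_y-\beta^2u_yu_r\bigr)\,r\,d\vartheta,\qquad u:=u_v-\psi_v .
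\]

For $0<r\le r_0$ the function $u$ satisfies the Neumann condition and $\cL u=0$, which is the Euler--Lagrange equation of $\mathcal A_2$. Since $\mathcal A_2$ does not involve $y$ explicitly, the last integral is independent of $r$. Write $u=\sigma\tau G_{p_e}/\beta+u'$, with $u'$ smooth near $p_e$. The terms quadratic in $G_{p_e}$ vanish by parity. As $r\to0$, those quadratic in $u'$ tend to $0$, and the mixed terms tend to $-\pi\sigma\tau\,u'_y(p_e)$. The sum over $v=e^\pm$ is
\[
\pi\eps^2q_e\Bigl(\sum_{f\ne e}\Gamma_{ef}q_fk'(\theta_e-\theta_f)-(a_{e^+}-a_{e^-})\cdot ip_e\Bigr)=\frac{\pi\eps^2}2\frac{\partial\cH}{\partial\theta_e}.\qedhere
\]
\end{proof}

\subsection*{From balanced configurations to minimal surfaces}

\begin{prop}[Gluing]\label{glue}
For each $\Lambda$ there is $L_0$ with the following property. For every $\Lambda$-balanced configuration with $L\ge L_0$, some point of $\cB$ defines a smooth free boundary minimal immersion of the surface of its diagram into $\B^3$.
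\end{prop}

\begin{proof}
We define a map $(X,\phi,\psi)\mapsto(X',\phi',\psi')$ on $\cB$. Let $(\phi'_e,\ell_e)$ be given by Lemma \ref{lincat} with $f=-\chi(r/2\varrho)(\cI_e-J\phi_e)$. Let $(\psi'_v,\alpha_v)$ be given by Lemma \ref{lindisc} with $f=-\cO_v$. By Lemma \ref{err},
\[
\|\phi_e'\|_2\lesssim\eps^2,\qquad\|\psi_v'\|_2+|\alpha_v|\lesssim\eps^{8/5}.
\]
Finally put
\[
\mathcal G:=\Bigl(\bigl(-2m_e/\eps\bigr)_e,\ \bigl(2F_e/\pi\eps^2\bigr)_{e\ne e_0},\ \bigl(2\alpha_v/\eps-2T_v\bigr)_{v\ne v_0}\Bigr),\qquad
X':=X-D^2\cH(X^*)^{-1}\mathcal G .
\]
Lemma \ref{forces} gives $\mathcal G-D\cH(X)\lesssim\eps^{1/2}$. The third derivatives of $\cH$ are $\lesssim1$ on our ball of parameters. So Definition \ref{balanced} gives $X'-X^*\lesssim\eps^{4/5}+\eps^{1/2}$. For large $L$ the map therefore takes $\cB$ into itself.

The set $\cB$ is convex, and it is compact in the $C^2$ topology. The inhomogeneous terms depend continuously on the point of $\cB$ in the uniform norm, and they are bounded in $C^{0,1/2}$. Hence they depend continuously in $C^{0,1/4}$, and the map is continuous. By Schauder's theorem it has a fixed point.

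At the fixed point all $m_e$ vanish, so the pieces form an immersed surface $\Sigma$ meeting $\partial\B^3$ orthogonally. Moreover
\[
\cL\psi_v+\cO_v=\alpha_v\cdot\Delta W,\qquad\cI_e=\ell_e\hat w\quad\text{on }\{r\le2\varrho\}.
\]
By \eqref{split}, on the overlap $1\le|t|\le2$ we have $\mathcal N_e=\sigma\cM(\tilde u_v)=H_e$. Since $\hat w$ vanishes for $|t|\ge1$, we conclude that $\chi_e\mathcal N_e=0$. Thus the mean curvature of $\Sigma$ is $\ell_e\hat w/r^2$ on the core $e$, and $(\alpha_v-\eps T_v)\cdot\Delta W$ on the sheet $v$. The latter vanishes for $v\ne v_0$, because $\mathcal G=0$.

The rotation fields of $\R^3$ are Killing and tangent to $\partial\B^3$, so they have no flux through any part of $\partial\Sigma$. Apply the first variation formula with $\partial_y$ to the part of $\Sigma$ between the two curves defining $F_e$. As $L\to\infty$ this gives
\[
F_e=\ell_e\int\hat w\,\bigl(-\sech t\sin\vartheta+o(1)\bigr)\,dt\,d\vartheta=-(c_0+o(1))\,\ell_e,
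\]
with a constant $c_0>0$. Hence $\ell_e=0$ for $e\ne e_0$.

Only $\ell:=\ell_{e_0}$ and $\alpha:=\alpha_{v_0}-\eps T_{v_0}$ remain. Apply the first variation formula to all of $\Sigma$. On the support of $\Delta W$, the two rotations about horizontal axes have normal components $\pm w_j+o(1)$. By \eqref{W} they give $|\alpha|\le C|\ell|$. The rotation about the vertical axis has normal component $o(1)$ there, and it gives $|\ell|\le o(1)|\alpha|$. So $\ell$ and $\alpha$ vanish, and $\Sigma$ is minimal.

By elliptic regularity, a $C^{2,1/2}$ minimal surface meeting the sphere orthogonally is smooth up to its boundary.
\end{proof}

\subsection*{The main theorem}

\begin{theorem}[Main Theorem]
There is $N_0$ such that for $g\in\{4,6\}$ or $g\ge8$, $b\ge1$, and $g+b\ge N_0$, the surface $\Sigma_{g,b}$ admits a smooth unbranched free boundary minimal immersion into $\B^3$. As $g+b\to\infty$ these immersions converge as varifolds to the equatorial disc, with multiplicity three along even $g$ and four along odd $g$.
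\end{theorem}

\begin{proof}
Take the diagram of Section \ref{diag}. Proposition \ref{exist} provides a $\Lambda$-balanced configuration, with $\Lambda$ independent of $g$ and $b$ and with $L\ge N/3\ge(g+b)/6$. By Proposition \ref{ref}(iv) and the definition of $K$, its surface is $\Sigma_{g,b}$. For $g+b$ large, Proposition \ref{glue} gives the immersion.

The cores and the regions $\{r_e\le2\varrho\}$ of the sheets have total area $\lesssim\varrho^2$. Elsewhere the sheets are graphs of functions with $C^1$ norm $\lesssim\eps/\varrho$. There are three sheets for even $g$ and four for odd $g$, which proves the convergence.
\end{proof}

\end{document}
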